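\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\bT}{\mathbb T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\one}{\mathbf 1}
\newcommand{\bs}{\backslash}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Mp}{Mp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
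\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\numberwithin{equation}{section}

\title{Eisenstein congruences and central $L$-values in higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct non-endoscopic Eisenstein congruences, modulo any prime power,
on definite odd orthogonal groups of every rank, and show that they extend
to central $L$-values. For the resulting cuspidal representations $\Pi$ of
$\GL(2n)$, the normalized value $L(1/2,\Pi\otimes\chi_d)$ is congruent to
the $2n$-th power of the class number of $\Q(\sqrt d)$. Consequently, for
every $n$ there are cuspidal representations of $\GL(2n)$ over $\Q$, with
Galois image dense in $\GSp(2n)$, for which a positive proportion of the
quadratic twists have nonzero central value.

The main step is to exhibit suitable endoscopic forms as $p$-adic limits of
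non-endoscopic ones, in such a way that the twisted central values converge
uniformly in the discriminant.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The constant function on a definite quaternion algebra has the Hecke
eigenvalues of a weight 2 Eisenstein series, and its toric periods are class
numbers. A cusp form congruent to it therefore has twisted central
$L$-values congruent to squares of class numbers. Congruences of this kind
go back to Mazur \cite{Maz}, and Martin \cite{Mar} derived them from
Eichler's mass formula. Martin and Wakatsuki \cite{MW} then used mass
formulas to produce congruences of Hecke eigenvalues in higher rank. They
obtained non-endoscopic forms on certain unitary groups, but observed that
on odd orthogonal groups their congruences seem to come from $\GL(2)$.

In this paper we construct non-endoscopic Eisenstein congruences on
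$\SO(2n+1)$ for all $n$, together with the congruences for central
$L$-values.

Let $\Pi$ be a cuspidal representation of $\GL_{2n}(\A_\Q)$ of symplectic
type. We say it has \emph{weight} $w=(w_1,\dots,w_n)$ if $\Pi_\infty$ has
infinitesimal character $\{\pm w_i\}$, where $w_1>\dots>w_n>0$ lie in
$\frac12+\Z$. It then has a $p$-adic Galois representation with values in
$\GSp_{2n}$, and we say $\Pi$ has \emph{full monodromy} if the image is
Zariski dense. This excludes symmetric powers, tensor products and induced
representations. For a fundamental discriminant $d$, let $\chi_d$ and $h(d)$
be the quadratic character and class number of $\Q(\sqrt d)$.

We begin with an application, in which $p=3$.

\begin{thma}
For every $n\ge1$ there are infinitely many cuspidal representations $\Pi$
of $\GL_{2n}(\A_\Q)$ of symplectic type, with full monodromy and unramified
at all primes other than $2$, $5$ and $7$, such that
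\[ L(1/2,\Pi\otimes\chi_d)\neq0 \]
for a set of $d$ of lower density at least $7/64$ among the negative
fundamental discriminants.
\end{thma}

This follows from a congruence which holds for every prime $p$, to any
depth. Fix $p$, an isomorphism $\C\simeq\C_p$, and three distinct primes
$q_1,q_2,q_3$ different from $p$. Put $S=\{2,3,p,q_1,q_2,q_3\}$. Let $\cD$
be the set of fundamental discriminants $d<-4$ such that no $q_i$ splits in
$\Q(\sqrt d)$. Two elements of $\cD$ are in the same \emph{class} if their
ratio is a square in $\Q_\ell$ for all $\ell\in S$. There are finitely many
classes. For $\ell\notin S$, let
$H_\ell(\Pi)=\det(X-\ell^{1/2}c_\ell)$, where $c_\ell$ is the Satake
parameter of $\Pi_\ell$.

\begin{thmb}
Let $n,r\ge1$. There are infinitely many cuspidal representations $\Pi$ of
$\GL_{2n}(\A_\Q)$ of symplectic type, with full monodromy and unramified at
all primes other than $q_1,q_2,q_3$, such that
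\begin{enumerate}
\item[(i)] $H_\ell(\Pi)\equiv(X-1)^n(X-\ell)^n \bmod p^r$ for all
$\ell\notin S$; and
\item[(ii)] for all $d\in\cD$,
\[ \frac{|d|^{w_1+\dots+w_n}\,L(1/2,\Pi\otimes\chi_d)}{\Omega}
   \equiv h(d)^{2n} \mod p^r, \]
where $w$ is the weight of $\Pi$, and $\Omega\in\C^\times$ depends only on
$\Pi$ and the class of $d$.
\end{enumerate}
Each such $\Pi$ that we construct is the transfer of an algebraic modular
form on a definite $\SO(2n+1)$.
\end{thmb}

Part (i) is a congruence with a minimal parabolic Eisenstein series. For
$p=2,3$ we have $\ell^2\equiv1 \bmod p$, so it implies a Hecke congruence
mod $p$ with the trivial representation of $\SO(2n+1)$, in the sense of
\cite{MW}.

Part (ii) has no exceptional discriminants. For instance, take $p=2$ and
$\{q_i\}=\{3,5,7\}$. Since $h(-\ell)$ is odd for primes
$\ell\equiv3\bmod4$, we get $\Pi$ in every even degree with
$L(1/2,\Pi\otimes\chi_{-\ell})\ne0$ for \emph{every} prime
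$\ell\equiv43\bmod420$.

For $n=1$, mod 3 congruences and the Davenport--Heilbronn theorem were used
to get positive proportions by James \cite{Jam}, Kohnen \cite{Koh99} and
Vatsal \cite{Vat}; see also \cite{KL}. For elliptic curves, proofs of
Goldfeld's conjecture and of its even case, building on Smith's work, have
recently been announced \cite{OAI,BT}. Much less is known in higher degree.
There are nonvanishing results for twists of $p$-power conductor \cite{DJR},
but for a general symplectic $\Pi$ even one nonvanishing quadratic twist is
hard to produce; see the introduction to \cite{GI}. We know of no earlier
example with $n\ge2$ and full monodromy for which a positive proportion was
proved. We stress that our $\Pi$ are constructed by a limiting process and
have very large weight. The method says nothing about a $\Pi$ given in
advance.

The proof has three steps: (1) show that twisted central values vary
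$p$-adically continuously, uniformly in $d$, near any form which has
multiplicity one among overconvergent forms; (2) check this multiplicity one
property for the constant function on $\SO(3)$; and (3) pass from $\Pi'$ and
$\Pi''$ to cuspidal representations close to $\Pi'\boxplus\Pi''$.

For (1) we use a twisted theta lift to $\Mp(2n)$. When $n=1$ this is
Kohnen's twisted Shintani lift \cite{Koh85}, and the $p$-adic variation of
Shintani lifts is due to Stevens \cite{Ste}. In (2) the class numbers come
from a mass formula.

Step (3) is the crux. With its natural refinement at $p$, an endoscopic form
deforms only to endoscopic forms. As in Bella\"iche--Chenevier \cite{BC04}
and Skinner--Urban \cite{SU}, one has to use a critical refinement to get
irreducible deformations. The usual classicality criterion then fails,
because there may be a companion form in which two weights are exchanged.
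However, exchanging these weights reverses the sign in Arthur's multiplicity
formula. We choose the weights so that the companion would be $p$-adically
close to a classical form which the multiplicity formula forbids, and
conclude that it does not exist. A related role for the multiplicity formula
at critical endoscopic points was found for $\SL(2)$ by Johansson and Ludwig
\cite{JL}.

We use the endoscopic classification for odd orthogonal groups, due to
Arthur \cite{Art} and, for inner forms, to Ishimoto \cite{Ish}. The results
on which \cite{Art} was conditional are supplied by the preprints
\cite{AGIKMS,HD}. What we need is stated in Section \ref{sec:endo}.

Section \ref{sec:orth} recalls this classification and gives a cuspidality
criterion. Sections \ref{sec:theta} and \ref{sec:padic} carry out step (1),
and Section \ref{sec:mass} carries out step (2). Section \ref{sec:lift}
contains step (3) and the proofs of Theorems A and B.

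\subsection*{Notation}
We keep $p$, $q_i$, $S$ and $\cD$ as above, and write $\A=\A_\Q$. We let
$\cO$ be the ring of integers of $\C_p$, with $\ord(p)=1$. All $L$-functions
are finite Euler products. We fix a representative of each class in $\cD$,
and $d_0$ always denotes the representative of the class of $d$. If $\Pi$ is
a sum of symplectic cuspidal representations, of total weight $w$, and
$L(1/2,\Pi\otimes\chi_{d_0})\ne0$, we put
\[ R_\Pi(d)=\Big|\frac d{d_0}\Big|^{w_1+\dots+w_n}
   \frac{L(1/2,\Pi\otimes\chi_d)}{L(1/2,\Pi\otimes\chi_{d_0})}. \]
Both $R_\Pi$ and $H_\ell(\Pi)$ are multiplicative for $\boxplus$.

We index weights either by $\lambda\in\Z^n$ or by $w$, where
$w_i=\lambda_i+n-i+\frac12$. With $|\lambda|=\sum\lambda_i$ we have
$\sum w_i=|\lambda|+n^2/2$. The \emph{gaps} are $g_j=w_j-w_{j+1}$ for $j<n$
and $g_n=2w_n$. We write $\lambda_m\to\lambda$ if, for each $k$, we have
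$\lambda_m\equiv\lambda\bmod(p-1)p^k$ for large $m$. A sequence of weights
is \emph{lacunary} if $w_n$ and all $w_i/w_{i+1}$ tend to $+\infty$. Any
fixed nonzero linear form tends to $\pm\infty$ along a lacunary sequence,
and any weight is the limit of a lacunary sequence.

\section{Odd orthogonal groups}\label{sec:orth}

\subsection{Levels}
A \emph{level} of rank $n$ is a pair $(\Sigma,\Gamma)$ of disjoint subsets
of $\{q_1,q_2,q_3\}$ with $|\Sigma|\equiv n(n+1)/2\bmod2$. By this parity
condition there is a positive definite quadratic space $(V,Q)$ over $\Q$, of
dimension $2n+1$ and square determinant, such that $G=\SO(V)$ is non-split
at exactly the primes in $\Sigma$. Fix a lattice $L\subset V$ which is
self-dual outside $S$, and put $K_\ell=\SO(L_\ell)$ for $\ell\notin S$.

For $\ell\ne p$ define an idempotent $e_\ell$ in the Hecke algebra of
$G_\ell=G(\Q_\ell)$ as follows. If $\ell\in\Sigma$, it is the projector onto
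Iwahori-fixed vectors. If $\ell\in\Gamma$, it is the sign idempotent of the
finite Iwahori--Hecke algebra. In this case an irreducible $\pi_\ell$ has
$e_\ell\pi_\ell\ne0$ if and only if it is generic and Iwahori-spherical
\cite{BM}. For all other $\ell$, it is the projector onto the vectors fixed
by a hyperspecial subgroup, which is $K_\ell$ if $\ell\notin S$. Put
$e=\bigotimes e_\ell$.

An automorphic representation $\pi$ of $G(\A)$ has level $(\Sigma,\Gamma)$
if $e\pi\neq0$. It has weight $\lambda$ if $\pi_\infty$ is the
representation $V_\lambda$ of highest weight $\lambda$.

\subsection{Endoscopic classification}\label{sec:endo}
We use the following results of \cite{Art,Ish}, with the complements
indicated.

\smallskip
(E1) Each $\pi$ has a parameter $\boxplus_k\,\Pi_k\boxtimes\nu_k$, with
$\Pi_k$ cuspidal and $\nu_k$ an irreducible representation of $\SL_2$. It is
determined by almost all Satake parameters of $\pi$, and has the same
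infinitesimal character \cite{Shin}. If all $\nu_k$ are trivial, the $\Pi_k$
are distinct and symplectic, and they are tempered everywhere \cite{Car}. We
then call $\pi$ \emph{tempered}, and write $\Pi=\boxplus\,\Pi_k$. By the
infinitesimal character, this holds whenever all gaps exceed $1$.

\smallskip
(E2) For a tempered local parameter $\phi$, let $A_\phi$ be the $\F_2$-vector
space on the irreducible symplectic summands of $\phi$. Counting
multiplicities attaches an element $a(\phi_1)\in A_\phi$ to each symplectic
subrepresentation $\phi_1$. The members of the packet of $\phi$ on $G_v$ are
labelled by characters $\eta_v$ of $A_\phi$. For finite $v$, these are the
characters with $\eta_v(a(\phi))=1$ if $G_v$ is split, and
$\eta_v(a(\phi))=-1$ if not. For $v=\infty$, the only member is $V_\lambda$,
and $\eta_\infty$ takes the value $(-1)^{n-i+1}$ on the summand of weight
$w_i$ (see \cite{CR}). The automorphic representations with parameter $\Pi$
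are the products of local members satisfying
$\prod_v\eta_v(a(\Pi_{k,v}))=1$ for all $k$. They have multiplicity one.

\smallskip
(E3) Tempered packets are compatible with unitary parabolic induction and
with cuspidal supports \cite{Moe}. On the split group a packet has exactly
one generic member, labelled by $\eta=1$ \cite{Ato}. In particular, the
parameter of an Iwahori-spherical representation is trivial on inertia, and
for such a parameter the generic member is Iwahori-spherical.

\smallskip
Consider levels $(\Sigma',\Gamma')$, $(\Sigma'',\Gamma'')$ and
$(\Sigma,\Gamma)$ of ranks $n'$, $n''$ and $n=n'+n''$. We say the third is
\emph{compatible} with the first two if $\Sigma\cup\Gamma$ contains
$\Sigma'\cup\Gamma'\cup\Sigma''\cup\Gamma''$, and each $\ell\in\Sigma$ lies
in $\Sigma'\setminus(\Sigma''\cup\Gamma'')$ or in
$\Sigma''\setminus(\Sigma'\cup\Gamma')$.

\begin{lem}\label{lem:sign}
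For compatible levels, let $\Pi'$ and $\Pi''$ be cuspidal parameters of
representations $\pi'$ and $\pi''$ of the first two levels. Suppose they are
unramified at $p$ and their weights have no entry in common. List all $n$
entries in decreasing order, and let $I$ be the set of positions occupied by
$\Pi''$. There is an automorphic $\pi$ of level $(\Sigma,\Gamma)$ with
parameter $\Pi'\boxplus\Pi''$ if and only if
\begin{equation}\label{eq:sign}
 \prod_{i\in I}(-1)^{n-i+1}=(-1)^{|\Sigma\cap\Sigma''|}.
\end{equation}
\end{lem}

\begin{proof}
At $\ell\notin\Sigma\cup\Gamma$ the parameter is unramified and $A_\phi=0$.
At $\ell\in\Gamma$, by (E3), the generic member is the unique one not killed
by $e_\ell$, and it has $\eta_\ell=1$.

Let $\ell\in\Sigma\cap\Sigma'$. Then $\Pi''_\ell$ is unramified, so
$a(\Pi''_\ell)=0$. The packet contains the constituents of a representation
induced from $\pi'_\ell$ and unramified characters, and hence an
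Iwahori-spherical member. For $\ell\in\Sigma\cap\Sigma''$ the same applies
with the roles reversed, so every member has
$\eta_\ell(a(\Pi''_\ell))=-1$.

Thus the condition in (E2) for $\Pi''$ is \eqref{eq:sign}. The condition for
$\Pi'$ is equivalent to it, by the parity of $|\Sigma|$.
\end{proof}

\subsection{A cuspidality criterion}
A \emph{refined form} is a pair $(\pi,\alpha)$, where $\pi$ has some level
$(\Sigma,\Gamma)$ and is unramified at $p$, and
$\alpha=(\alpha_1,\dots,\alpha_n)$ is such that the Satake parameter of
$\pi_p$ has eigenvalues $\alpha_i^{\pm1}$. We require these $2n$ numbers to
be distinct. The \emph{slopes} are
\[ s_i=\ord(p^{w_i}\alpha_i). \]

\begin{prop}\label{prop:cusp}
Consider a sequence of tempered refined forms with lacunary weights and
fixed slopes, where $s_i<0$ for $2\le i\le n$. For all but finitely many of
them, $\Pi$ is cuspidal and has full monodromy.
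\end{prop}

\begin{proof}
Let $\rho$ be the sum of the semisimple Galois representations attached to
the $\Pi_k$. By \cite[Theorem 2.1.1]{BLGGT}, it takes values in
$\GSp_{2n}$, is pure of weight $1$, and is unipotent on inertia away from
$p$. At $p$ it is crystalline. Its Hodge--Tate weights are $\frac12+w_i$ and
its Frobenius slopes are $\frac12+w_i-s_i$, for
$i\in\{\pm1,\dots,\pm n\}$, where $w_{-i}=-w_i$ and $s_{-i}=-s_i$.

Suppose $\rho=\rho_1\oplus\rho_2$ with both summands nonzero. Let $I$ and
$I'$ index the Hodge--Tate weights and the Frobenius slopes of $\rho_1$.
Purity of $\det\rho_1$ gives $\sum_I w_i=0$, and weak admissibility then
gives $\sum_{I'}(w_i-s_i)=0$. Far out in the sequence, this forces $I=-I$
and $I'=-I'$. Let $I_+$ and $I'_+$ be the positive parts. Comparing the
Newton and Hodge polygons of $\rho_1$ at their midpoints, we get
\[ \sum_{i\in I'_+}(w_i-s_i)\le\sum_{i\in I_+}w_i. \]
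Using $\rho_2$, the same holds for the complements of $I'_+$ and $I_+$ in
$\{1,\dots,n\}$. So $\sum_{I'_+}w_i-\sum_{I_+}w_i$ is bounded, and
$I'_+=I_+$. The inequalities now say that $\sum s_i\ge0$ over both $I_+$ and
its complement. One of these nonempty sets omits $1$, a contradiction. Hence
$\rho$ is irreducible and $\Pi$ is cuspidal.

Let $\mathbf H$ be the Zariski closure of the image. The extension of $\Q$
cut out by $\pi_0(\mathbf H)$ is unramified away from $p$ by unipotence. It
is unramified at $p$ because a crystalline representation with finite image
is unramified. So $\mathbf H$ is connected, and is the product of the
scalars and a semisimple subgroup $\mathbf H'\subset\Sp_{2n}$. There are
finitely many such subgroups up to conjugacy, and $\mathbf H$ contains the
Hodge--Tate cocharacter. If $\mathbf H'$ had rank less than $n$, then $w$
would satisfy one of finitely many nontrivial linear relations, which
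lacunarity excludes. Finally, a proper connected semisimple subgroup of
$\Sp_{2n}$ of rank $n$ is a product of smaller symplectic groups, and acts
reducibly. Thus $\mathbf H'=\Sp_{2n}$.
\end{proof}

\section{Central values from theta series}\label{sec:theta}

For $x\in V^n$, let $Q(x)$ be its Gram matrix, with diagonal entries
$Q(x_i)$. Let $\nu$ be the spinor norm, and $\psi$ the standard character of
$\A/\Q$. For $d\in\cD$, let $\omega_d$ be the Weil representation of
$G(\A)\times\Mp_{2n}(\A)$ on $\cS(V(\A)^n)$ attached to $\psi$ and the form
$Q/|d|$, with the action of $G$ twisted as follows:
\begin{equation}\label{eq:twist}
 (g\Phi)(x)=\chi_d(\nu(g))\,\Phi(g^{-1}x).
\end{equation}
Invariance under a subgroup of $G$ will always refer to this action. Haar
measures are fixed independently of $d$, with
$\vol(L_\ell^n)=\vol(K_\ell)=1$ for $\ell\notin S$.

\subsection{Local test functions}

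\begin{lem}\label{lem:local}
Let $\ell\notin S$ divide $d$. The $K_\ell$-invariant functions on
$L_\ell^n/\ell L_\ell^n$ form a line. It is spanned by a function
$\Phi_{d,\ell}$ which is $\pm1$ on the tuples reducing to a basis of a
maximal isotropic subspace, and is $0$ elsewhere. This function is fixed by
$\Sp_{2n}(\Z_\ell)$. Moreover
$\langle g\Phi_{d,\ell},\Phi_{d,\ell}\rangle=0$ for
$g\in G_\ell\setminus K_\ell$, and
\[ \|\Phi_{d,\ell}\|^2=\ell^{-n(n+1)/2}\prod_{i=1}^n(1-\ell^{-2i}). \]
\end{lem}

\begin{proof}
On $K_\ell$, the character $\chi_d\circ\nu$ is the spinor character of
$\SO_{2n+1}(\F_\ell)$. Let $x\in(L/\ell L)^n$ span a subspace of dimension
$a\le n$, with radical of dimension $b\le a$. Its stabilizer contains the
special orthogonal group of a nondegenerate space of dimension $2n+1-a-b$.
The spinor character is nontrivial on this group unless $a=b=n$. The tuples
with $a=b=n$ form one orbit, whose stabilizer is unipotent of order
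$\ell^{n(n+1)/2}$. This gives the line and its generator. It also gives the
norm, since
$|\SO_{2n+1}(\F_\ell)|=\ell^{n(2n+1)}\prod_i(1-\ell^{-2i})$.

As $\ell$ exactly divides $d$, the lattices $L_\ell$ and $\ell L_\ell$ are
dual for $Q/|d|$. Hence the functions on $L_\ell^n/\ell L_\ell^n$ are stable
under $\Sp_{2n}(\Z_\ell)\subset\Mp_{2n}(\Q_\ell)$. This group preserves our
line. It is perfect because $\ell\ge5$, so it acts trivially.

For the matrix coefficient, the Cartan decomposition lets us assume that
$L_\ell=L_+\oplus L_0\oplus L_-$, with $L_\pm$ nonzero, dual and isotropic,
and that $g$ is diagonal, acting by positive powers of $\ell$ on $L_+$ and
trivially on $L_0$. Write $x=(x_+,x_0,x_-)$. If $x$ and $g^{-1}x$ are
integral, then $x_+\equiv0\bmod\ell$, and $\Phi_{d,\ell}(g^{-1}x)$ does not
depend on $x_-$. But replacing $x_-$ with $ux_-$, for $u\in\GL(L_-)$,
multiplies $\Phi_{d,\ell}(x)=\Phi_{d,\ell}(0,x_0,x_-)$ by the Legendre
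symbol of $\det u$. So the integral over $x_-$ vanishes.
\end{proof}

For $\ell\notin S$ not dividing $d$, let $\Phi_{d,\ell}$ be the
characteristic function of $L_\ell^n$.

For $v\in S\cup\{\infty\}$, write $d/d_0=u_v^2$, with $u_\infty>0$ and
$u_\ell\in\Z_\ell^\times$. Let $\cS_v=\cS(V_v^n)$, where at infinity we keep
only the polynomial multiples of $e^{-2\pi\tr Q(x)/|d_0|}$. The map
$\Phi(x)\mapsto\Phi(x/u_v)$ intertwines $\omega_{d_0,v}$ with
$\omega_{d,v}$. For $\Phi=\bigotimes_{v\in S\cup\{\infty\}}\Phi_v$, put
\[ \Phi_d(x)=\prod_{v\in S\cup\{\infty\}}\Phi_v(x_v/u_v)
   \prod_{\ell\notin S}\Phi_{d,\ell}(x_\ell), \]
and extend this linearly. We use the same notation when the factor at
infinity is omitted.

\subsection{The twisted theta kernel}
For $g\in G(\A)$ and $g'\in\Mp_{2n}(\A)$, put
\[ \theta_d(\Phi)(g,g')=\sum_{x\in V^n}(\omega_d(g,g')\Phi_d)(x). \]
For a rational symmetric matrix $T$, its $T$-th Fourier coefficient at
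$g'=1$ is
\begin{equation}\label{eq:coef}
 \theta_{d,T}(\Phi)(g)=\sum_{Q(x)=|d|T}(g\Phi_d)(x).
\end{equation}
We will use the following consequence of the density of
$\Sp_{2n}(\Q)\Sp_{2n}(\Q_\ell)$ in $\Sp_{2n}(\A)$.

\smallskip
(SA) For any prime $\ell$, a nonzero automorphic form on $\Mp_{2n}(\A)$ has
a translate under $\Mp_{2n}(\Q_\ell)$ with a nonzero Fourier coefficient at
$g'=1$.

\smallskip
Let $\pi$ be tempered and unramified outside $S$. A superscript $\pi$ will
denote orthogonal projection to $\pi$ in the variable $g$. We need three
results on theta lifts. They are usually stated for
$\mathrm O(V)=G\times\{\pm1\}$. Since exactly one extension of a local
representation of $G$ has a nonzero lift, they take the following form.

\smallskip
(T1) \cite{AB,GS,GT} For each $v$ there is a unique irreducible
$\sigma_{d,v}$ admitting a nonzero map
$\Lambda_v:\omega_{d,v}\to\pi_v\otimes\sigma_{d,v}$, and $\Lambda_v$ is
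unique up to a scalar. The element $-1\in\mathrm O(V_v)$ acts on this
quotient by a sign, and the product of these signs is
$\varepsilon(1/2,\Pi\otimes\chi_d)$. For $\ell\notin S$, the representation
$\sigma_{d,\ell}$ is a constituent of the principal series obtained,
relative to $\psi$, by twisting the inducing characters of $\pi_\ell$ by
$\chi_d\chi_{|d|}\chi_V$. Here $\chi_V$ depends only on $V$, and
$\chi_d\chi_{|d|}=\chi_{-4}$.

\smallskip
(T2) \cite{Yam,GQT} Suppose $\varepsilon(1/2,\Pi\otimes\chi_d)=1$. The
global lift of $\pi$ is cuspidal, since temperedness rules out lifts to
smaller metaplectic groups. It is zero or isomorphic to
$\bigotimes\sigma_{d,v}$. Let $\Phi$ and $\varphi\in\pi$ be factorizable,
with $\varphi$ spherical outside $S$, and let $S'=S\cup\{\ell\mid d\}$. The
Rallis inner product formula says that the lift
$\int\theta_d(\Phi)(g,\cdot)\overline{\varphi(g)}\,dg$ has square norm
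\[ C\,\frac{L^{S'}(1/2,\Pi\otimes\chi_d)}{\prod_{i=1}^n\zeta^{S'}(2i)}
 \prod_{v\in S'\cup\{\infty\}}\int_{G_v}\langle g\Phi_{d,v},\Phi_{d,v}\rangle
 \overline{\langle g\varphi_v,\varphi_v\rangle}\,dg. \]
Here $\|\varphi_\ell\|=1$ for $\ell\notin S$, and $C>0$ depends only on the
measures. The local integrals converge and do not vanish identically.

\smallskip
(T3) \cite[Theorem 1.4]{GI}, \cite{Ish} The part of the discrete spectrum of
$\Mp_{2n}$ with generic parameters is multiplicity free.

\begin{prop}\label{prop:wald}
We have $\theta_{d_0}^\pi\ne0$ if and only if
$L(1/2,\Pi\otimes\chi_{d_0})\ne0$. In that case, for each $d$ in the class
of $d_0$ there is a number $c(d)$ such that
$\theta_d^\pi(\Phi)=c(d)\,\theta_{d_0}^\pi(\Phi)$ for all $\Phi$, and
\[ c(d)^2=\Big|\frac d{d_0}\Big|^{n^2/2}
   \frac{L(1/2,\Pi\otimes\chi_d)}{L(1/2,\Pi\otimes\chi_{d_0})}. \]
\end{prop}

\begin{proof}
We track the dependence of (T2) on $d$. The substitutions $x\mapsto x/u_v$
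contribute $|d/d_0|^{n(2n+1)/2}$. By Lemma \ref{lem:local}, each
$\ell\in S'\setminus S$ contributes $\ell^{-n(n+1)/2}$, once the Euler
factors of $\prod\zeta(2i)$ are included. The Euler factors of
$\Pi\otimes\chi_d$ at these primes are $1$. At $S$ they are finite, nonzero
and constant on the class. So the square norm is
\begin{equation}\label{eq:norm}
 C(\varphi,\Phi)\,|d|^{n^2/2}L(1/2,\Pi\otimes\chi_d),
\end{equation}
where $C(\varphi,\Phi)$ is constant on the class and not identically zero.
If the root number is $-1$, then $\theta_d^\pi=0$ by (T1), because the theta
kernel is invariant under $-1\in\mathrm O(V)(\Q)$. The $L$-value is then
also zero, so \eqref{eq:norm} holds in all cases. This proves the first
claim, and the second when $\theta_d^\pi=0$.

Suppose $\theta_d^\pi$ and $\theta_{d_0}^\pi$ are both nonzero. We have
$\sigma_{d,v}\simeq\sigma_{d_0,v}$ for $v\in S\cup\{\infty\}$. For
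$\ell\notin S$, both are spherical by Lemma \ref{lem:local}, and they lie in
the same principal series, so they are again isomorphic. By (T3), the two
global lifts are the same space $\sigma$ of cusp forms. The uniqueness of
the $\Lambda_v$ now gives the constant $c(d)$, and \eqref{eq:norm} gives the
stated value for $|c(d)|^2$.

It remains to see that $c(d)$ is real. By (SA) there are $T$ and $\Phi$ with
$\theta_{d_0,T}^\pi(\Phi)\neq0$, and we may take $\Phi$ real. The functions
\eqref{eq:coef} are then real. So are their projections to $\pi$, because
$\pi$ is self-dual and has multiplicity one.
\end{proof}

\section{$p$-adic deformations}\label{sec:padic}

\subsection{Overconvergent forms}
We use the standard spaces of overconvergent algebraic modular forms (see
\cite{Loe}), but only in integral weights.

Write $V_p=Y\oplus V_0\oplus Y^*$, with $Y$ and $Y^*$ maximal isotropic, and
fix a basis $y_1,\dots,y_n$ of $Y$. Let $B$ be the Borel subgroup
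stabilizing the resulting flag, and $N^-$ the opposite unipotent subgroup.
In a Chevalley model adapted to these, let $J=N^-(p\Z_p)B(\Z_p)$ be the
Iwahori subgroup. Let $t_j$ be the diagonal element multiplying
$y_1,\dots,y_j$ by $p$ and fixing the other $y_i$.

For $\lambda\in\Z^n$, let $A_\lambda$ be the space of rigid analytic
functions on $N^-(p\cO)B(\cO)$ with $f(gb)=\lambda(b)f(g)$. Restriction to
the polydisc $N^-(p\cO)$ identifies $A_\lambda$ with a Tate algebra $A$
which does not depend on $\lambda$. The group $J$ acts by left translation,
and we put $(t_j*f)(z)=f(t_j^{-1}zt_j)$ for $z\in N^-(p\cO)$. For dominant
$\lambda$, the functions which are algebraic on $G$ form the subspace
$V_\lambda$. On it, $t_j*$ is $\lambda(t_j)$ times the action of $t_j$.

Fix a neat open compact subgroup $K^p$ of $G(\A_f^p)$, equal to $K_\ell$
outside $S$, under which $e$ is bi-invariant. Put
\[ M_\lambda=\{\varphi:G(\Q)\bs G(\A_f)/K^p\to A_\lambda\ :\
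   \varphi(gk)=k^{-1}\varphi(g)\text{ for }k\in J\}. \]
The Hecke operators away from $p$ act on $M_\lambda$. So do the commuting
operators $U_j=[Jt_jJ]$, defined using $t_j*$, and $U=U_1\cdots U_n$ is
compact. Let $\bT$ be the commutative $\C_p$-algebra generated by $e$, the
$U_j$, and the spherical Hecke operators outside $S$.

Evaluation at double coset representatives identifies all the $M_\lambda$
with one Banach space, a finite sum of copies of $A$. The action of $k\in J$
on $A$ depends on $\lambda$ only through a factor $\prod b_i^{\lambda_i}$,
where the functions $b_i$ take values in $\Z_p^\times(1+p\cO)$. Hence:
\begin{equation}\label{eq:cont}
\parbox{0.85\textwidth}{the $U_j$ and the double coset operators away from
$p$ have norm at most $1$, and modulo $p^k$ they depend only on $\lambda$
modulo $(p-1)p^k$.}
\end{equation}

By an \emph{eigensystem} we mean a character $\kappa$ of $\bT$ with
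$\kappa(U)\ne0$ and $\kappa(e)=1$. Its generalized eigenspace
$M_\lambda(\kappa)$ is finite dimensional. Given Satake parameters outside
$S$, a tuple $\alpha$ and any weight $w$, we get an eigensystem by setting
\begin{equation}\label{eq:kappa}
 \kappa(U_j)=\prod_{i\le j}p^{w_i}\alpha_i .
\end{equation}
For dominant $\lambda$, the forms with values in $V_\lambda$ are called
\emph{classical}. They make up $\bigoplus\pi_f^{K^pJ}$, where $\pi$ runs
over the automorphic representations of weight $\lambda$. If $(\pi,\alpha)$
is a tempered refined form, then $\pi_p$ is a full principal series, and
\eqref{eq:kappa} occurs in $\pi_p^J$ with multiplicity one.

Let $\lambda^{[j]}$ be the weight obtained by exchanging $w_j$ and $w_{j+1}$
if $j<n$, or by negating $w_n$ if $j=n$. The $j$-th \emph{companion}
$\kappa^{[j]}$ of $\kappa$ is given by \eqref{eq:kappa} with this weight and
the same $\alpha$. It differs from $\kappa$ only in that
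$\kappa^{[j]}(U_j)=p^{-g_j}\kappa(U_j)$.

\begin{lem}\label{lem:class}
Let $\lambda$ be dominant. If $M_{\lambda^{[j]}}(\kappa^{[j]})=0$ for all
$j$, then $M_\lambda(\kappa)$ consists of classical forms. The $j$-th
condition holds if $\ord\kappa(U_j)<g_j$.
\end{lem}

\begin{proof}
Let $X_j$ be the $j$-th negative simple root vector. Right differentiation
by $X_j^{g_j}$ gives the usual BGG map $A_\lambda\to A_{\lambda^{[j]}}$. A
function killed by all these maps generates a finite dimensional module
under right differentiation, and so lies in $V_\lambda$. The maps commute
with left translation. Comparing the normalizations of the $U_i$, we see
that they send $M_\lambda(\kappa)$ to $M_{\lambda^{[j]}}(\kappa^{[j]})$. The
last claim holds because $\|U_j\|\le1$.
\end{proof}

The next lemma applies equally to $\bT[e']$, for any Hecke operator $e'$
away from $p$ which commutes with $\bT$.

\begin{lem}\label{lem:pert}
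Let $\lambda_m\to\lambda$ be arbitrary weights. Let $P$ be the spectral
projector onto $M_\lambda(\kappa)$, and $k$ its rank.
\begin{enumerate}
\item[(a)] If $k=0$ and $\kappa_m\to\kappa$ pointwise, then
$M_{\lambda_m}(\kappa_m)=0$ for large $m$.
\item[(b)] If $k>0$, then for large $m$ there are projectors $P_m\to P$ of
rank $k$ in the closure of the image of $\bT$ on $M_{\lambda_m}$. Any
eigensystems $\kappa_m$ occurring in their images tend to $\kappa$,
uniformly on the operators in \eqref{eq:cont} which lie in $\bT$.
\end{enumerate}
\end{lem}

\begin{proof}
By Riesz theory, $M_\lambda=F\oplus F'$ as a $\bT$-module, where $F$ is
finite dimensional and $U$ has spectral radius less than $|\kappa(U)|$ on
$F'$. Choose $a\in\bT$ with $\kappa(a)=1$ which acts on $F$ as $P$. Then
$a\,(U/\kappa(U))^{p^i}\to P$ as $i\to\infty$. Pass to an equivalent norm
for which $\|P\|\le1$. We obtain $b\in\bT$ with $\kappa(b)=1$ and
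$\|b-P\|<\epsilon<1$. By \eqref{eq:cont}, the operator $b_m$ by which $b$
acts on $M_{\lambda_m}$ also satisfies $\|b_m-P\|<\epsilon$ for large $m$.

If $P=0$, the eigenvalues of $b_m$ have absolute value less than $\epsilon$,
whereas $\kappa_m(b)\to1$. This proves (a).

For (b), iterating $z\mapsto3z^2-2z^3$ converges uniformly on the ball
$\|z-P\|<\epsilon$ to an idempotent in that ball. Starting from $b$ gives
$P$, as $b$ commutes with $P$. Starting from $b_m$ thus gives idempotents
$P_m\to P$. Idempotents at distance less than $1$ have the same rank.
Finally, $(a-\kappa(a))^kP=0$ for every $a\in\bT$, so
$(a-\kappa(a))^kP_m\to0$, with the uniformity provided by \eqref{eq:cont}.
\end{proof}

\subsection{Theta elements}
For $x\in V_p^n$ and $g\in G(\C_p)$, put
\[ \Delta_j(x,g)=\det\big(\langle x_a,gy_b\rangle\big)_{a,b\le j},\qquad
 f_{\lambda,x}(g)=\prod_{j=1}^n\Delta_j(x,g)^{\lambda_j-\lambda_{j+1}}, \]
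where $\lambda$ is dominant and $\lambda_{n+1}=0$. Then
$x\mapsto f_{\lambda,x}$ is a nonzero $G$-equivariant polynomial map to
$V_\lambda$, homogeneous of degree $|\lambda|$. For $c\in\Z^n$, let
\[ \cU_c=\{x\in V_p^n:\ \Delta_j(x,z)\in p^{c_j}\Z_p^\times(1+p\cO)
   \text{ for all $j$ and all }z\in N^-(p\cO)\}. \]
These sets are open, disjoint, and stable under $J$ and $\Z_p^\times$. Put
$\cU=\{x:\Delta_j(x,1)\ne0\text{ for all }j\}$ and $t=t_1\cdots t_n$. As
$k\to\infty$, we have $t^{-k}zt^k\to1$ uniformly for $z\in N^-(p\cO)$.
Therefore
\begin{equation}\label{eq:contract}
 \text{a large power of $t$ moves any compact subset of $\cU$ into }
 \textstyle\bigcup_c\cU_c .
\end{equation}

A \emph{datum} for the class of $d_0$ consists of a matrix $T$ and a
function $\Phi\in\bigotimes_{\ell\in S}\cS_\ell$, invariant under the
$S$-part of $K^pJ$, whose support at $p$ lies in a single $\cU_c$. Given a
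datum, define
\[ \Theta_{d,\lambda}(g)=p^{-\sum_j c_j(\lambda_j-\lambda_{j+1})}
 \sum_{Q(x)=|d|T}(g\Phi_d)(x)\,f_{\lambda,g_p^{-1}x},
 \qquad g\in G(\A_f). \]
This is a classical element of $M_\lambda$. (Spinor norms of elements of
$G(\Q)$ are positive, so the finite part of $\chi_d\circ\nu$ is trivial on
$G(\Q)$.) The values of $\Phi_d$ are, up to sign, among the finitely many
values of $\Phi$. By the definition of $\cU_c$, it follows that
\begin{equation}\label{eq:unif}
\parbox{0.85\textwidth}{the $\Theta_{d,\lambda}$ are bounded, and if
$\lambda_m\to\lambda$ then $\Theta_{d,\lambda_m}\to\Theta_{d,\lambda}$
uniformly in $d$.}
\end{equation}

For $\xi\in V_\lambda^*$, put
$\Phi_\xi(x)=\xi(f_{\lambda,x})e^{-2\pi\tr Q(x)/|d_0|}\in\cS_\infty$. A
classical form is the same as a $G(\R)$-map from $V_\lambda^*$ to the space
of automorphic forms of level $K^pJ$. By \eqref{eq:coef} and homogeneity,
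$\Theta_{d,\lambda}$ corresponds to
\begin{equation}\label{eq:dict}
 \xi\longmapsto|d/d_0|^{|\lambda|/2}\,\theta_{d,T}(\Phi\otimes\Phi_\xi),
\end{equation}
up to a nonzero factor independent of $d$. Proposition \ref{prop:wald}
therefore gives the following.

\begin{lem}\label{lem:ratio}
Let $\pi$ be tempered of weight $\lambda$. If
$\Theta^\pi_{d_0,\lambda}\ne0$, then $L(1/2,\Pi\otimes\chi_{d_0})\ne0$, and
$\Theta^\pi_{d,\lambda}=\gamma(d)\Theta^\pi_{d_0,\lambda}$ with
$\gamma(d)^2=R_\Pi(d)$. \qed
\end{lem}

We must check that the support condition at $p$ loses no information. Let
$(\pi,\alpha)$ be a tempered refined form. Let $\mu$ be the unramified
unitary character of $B(\Q_p)$ with $\mu(t_j)=\alpha_1\cdots\alpha_j$, and
let $\xi_p$ be a nonzero functional on $\pi_p$ which transforms under
$B(\Q_p)$ by $\delta_B^{1/2}\mu$. Its restriction to $\pi_p^J$ is the
eigenfunctional for \eqref{eq:kappa}. Put
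$\Xi=(\xi_p\otimes1)\circ\Lambda_p:\cS_p\to\sigma_{d_0,p}$.

\begin{lem}\label{lem:test}
There is a $J$-invariant $\Phi_p$, supported in some $\cU_c$, with
$\Xi(\Phi_p)\ne0$.
\end{lem}

\begin{proof}
We first show that $\Xi$ is nonzero on $\cS(\cU)$. Let $W=\Q_p^{2n}$ be the
symplectic space. A Fourier transform in the $Y$-components of $x$ gives the
mixed model \cite{Kud}
\[ \cS_p\simeq\cS(\Hom(Y,W))\otimes\cS(V_0^n). \]
Here $\Mp_{2n}(\Q_p)$ acts on the first factor through its linear action on
$W$. The group $\GL(Y)$ acts only on the first factor, linearly, up to a
quadratic character and an integral power of $|\det|$. The matrix
$(\langle x_a,y_b\rangle)$ is unaffected by the Fourier transform, and
becomes the composite of $Y\to W$ with the quotient by a fixed Lagrangian.

Suppose $\Xi$ kills $\cS(\cU)$. Every $n$-dimensional subspace of $W$ is
transverse to some Lagrangian. So the $\Sp(W)$-translates of the open set
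corresponding to $\cU$ cover the injective maps $Y\to W$. As $\Xi$ is
nonzero and $\Mp_{2n}(\Q_p)$-equivariant, we obtain a nonzero distribution
on the set of non-injective maps which transforms by a character under the
Borel subgroup $B_Y$ of $\GL(Y)$. On the $j$-th diagonal entry $\tau$, this
character has absolute value $|\tau|^a$ with $a\in\frac12+\Z$, because
$\delta_B^{1/2}=|\tau|^{n-j+1/2}$ there and $\mu$ is unitary.

By \cite[\S6]{BZ}, some $B_Y$-orbit carries such a distribution. On a
stabilizer, the character is then a ratio of modulus characters, so it is
the absolute value of an algebraic character. But each orbit of
non-injective maps contains a map killing some $y_j$, and the stabilizer of
that map contains the $j$-th diagonal $\GL_1$. This forces $a\in\Z$, a
contradiction.

Now take $\Phi\in\cS(\cU)$ with $\Xi(\Phi)\ne0$. Then $\Xi(t^k\Phi)\ne0$ for
all $k$. For large $k$, the function $t^k\Phi$ is fixed by $N^-(p\Z_p)$, and
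is supported in $\bigcup\cU_c$ by \eqref{eq:contract}. As $\Xi$ is invariant
under $B(\Z_p)$, averaging $t^k\Phi$ over $J$ does not change its image. The
restriction of this average to a suitable $\cU_c$ is the desired $\Phi_p$.
\end{proof}

\subsection{Deforming central values}

\begin{defn}\label{def:good}
Let $(\pi,\alpha)$ be a refined form of weight $\lambda$, with eigensystem
$\kappa$ and with $s_i<0$ for $2\le i\le n$.

We call it \emph{good} if $\pi$ is tempered, $M_\lambda(\kappa)$ consists of
classical forms, and $L(1/2,\Pi\otimes\chi_{d_0})\ne0$ for every class.

We call it a \emph{base point with profile} $R:\cD\to\C_p$ if the following
hold. First, $\kappa$ extends to some $\bT[e']$ so that its spectral
projector $P$ has rank one. Second, each class has a datum with
$P\Theta_{d_0,\lambda}\ne0$ and
$(P\Theta_{d,\lambda}/P\Theta_{d_0,\lambda})^2=R(d)$.
\end{defn}

A profile is bounded, by \eqref{eq:unif}. We say a sequence of good forms
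\emph{converges to} $((H_\ell),R)$ if $H_\ell(\Pi_m)\to H_\ell$ uniformly
for $\ell\notin S$, and $R_{\Pi_m}\to R$ uniformly on $\cD$.

\begin{prop}\label{prop:base}
A good form is a base point with profile $R_\Pi$.
\end{prop}

\begin{proof}
By (E2), $M_\lambda(\kappa)$ is a sum of pairwise non-isomorphic simple
modules for the algebra $e\mathcal He$, where $\mathcal H$ is the Hecke
algebra at $S\setminus\{p\}$. One of them comes from $\pi$. Choose
$e'\in e\mathcal He$ acting as a rank one projector on that summand and as
zero on the others, and put $\kappa(e')=1$. Then $P$ has rank one. On
classical forms it is given by projection to $\pi$, followed by a functional
$\xi^p\otimes\xi_p$, where $\xi^p$ is a nonzero $K^p$-invariant functional
on $\pi_f^p$.

Fix a class. By Proposition \ref{prop:wald}, $\theta_{d_0}^\pi$ is nonzero,
so it is the product of the surjections $\Lambda_v$. Take $\Phi_p$ as in
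Lemma \ref{lem:test}. Since $G(\R)$ is compact, $\Lambda_\infty$ is an
isomorphism on the $\pi_\infty$-isotypic part of $\cS_\infty$. So
$\Lambda_\infty(\Phi_\xi)\ne0$ for $\xi\ne0$. Hence there is a function
$\Phi^p$ at the places in $S\setminus\{p\}$ such that
\[ (\xi^p\otimes\xi_p)\,
   \theta_{d_0}^\pi(\Phi^p\otimes\Phi_p\otimes\Phi_\xi)\ne0 \]
in $\pi_\infty\otimes\sigma$. Apply (SA) at a prime of $S\setminus\{p\}$.
This changes only $\Phi^p$, and lets us assume that the $T$-th Fourier
coefficient at $g'=1$ is nonzero for some $T$. We may also average $\Phi^p$
over $K^p$. By \eqref{eq:dict}, the datum $(T,\Phi^p\otimes\Phi_p)$ has
$P\Theta_{d_0,\lambda}\ne0$. Now apply Lemma \ref{lem:ratio}.
\end{proof}

\begin{thm}\label{thm:deform}
Let $(\pi,\alpha)$ be a base point of weight $\lambda$ with profile $R$, and
let $\lambda_m\to\lambda$ be lacunary. For large $m$ there are good forms
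$(\pi_m,\alpha_m)$ of weight $\lambda_m$, with the same level and slopes as
$(\pi,\alpha)$, whose parameters are cuspidal with full monodromy. Their
eigensystems tend to $\kappa$, and they converge to $((H_\ell(\pi)),R)$.
\end{thm}

\begin{proof}
Lemma \ref{lem:pert}(b) gives rank one projectors $P_m\to P$, with
eigensystems $\kappa_m\to\kappa$. For large $m$ we have
$\ord\kappa_m(U_j)=\ord\kappa(U_j)$, while the gaps tend to infinity. By
Lemma \ref{lem:class}, the generalized eigenspace of $\kappa_m|_\bT$ is
classical. As $P_m$ has rank one and preserves each summand of the classical
space, it kills all of them but one. Call the corresponding representation
$\pi_m$. It has the same level as $\pi$, and is tempered by (E1).

Define $\alpha_m$ by \eqref{eq:kappa}. Then $\pi_{m,p}$ is a constituent of
the unramified principal series with parameter $\alpha_m$. By lacunarity,
the numbers $\ord(\alpha_{m,i}^{\pm1})$ differ pairwise by more than $1$. So
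this principal series is irreducible, and $(\pi_m,\alpha_m)$ is a refined
form. Proposition \ref{prop:cusp} gives cuspidality and full monodromy.

By \eqref{eq:unif}, $P_m\Theta_{d,\lambda_m}\to P\Theta_{d,\lambda}$
uniformly in $d$. In particular $P_m\Theta_{d_0,\lambda_m}\ne0$ for large
$m$. Lemma \ref{lem:ratio} shows that $\pi_m$ is good and that
\[ R_{\Pi_m}(d)=\big(P_m\Theta_{d,\lambda_m}/P_m\Theta_{d_0,\lambda_m}\big)^2
   \longrightarrow R(d) \]
uniformly. The coefficients of $H_\ell$ are eigenvalues of
$\Z[\ell^{\pm1/2}]$-combinations of double coset operators, so they too
converge uniformly.
\end{proof}

\section{Congruences from mass formulas}\label{sec:mass}

In this section $n=1$ and the level is $(\{q\},\emptyset)$, where $q$ is one
of the $q_i$. Thus $V$ is the space of trace zero elements in the definite
quaternion algebra of discriminant $q$, and both $Q$ and $\nu$ are given by
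the reduced norm. The constant function $\one\in M_0$ has $T_\ell$-eigenvalue
$1+\ell$ and $U$-eigenvalue $p$. It is a refined form with $\alpha=p^{1/2}$
and $H_\ell=(X-1)(X-\ell)$. Let $\kappa$ be its eigensystem.

The slope is $1=g_1$, so the numerical criterion in Lemma \ref{lem:class}
just fails. We replace it with an argument in the style of Ribet, as used
for critical Eisenstein series in \cite{BC06,Maj}.

\begin{lem}\label{lem:eis}
The space $M_0(\kappa)$ is spanned by $\one$.
\end{lem}

\begin{proof}
By strong approximation, the classical forms in $M_0(\kappa)$ are constant.
So it suffices to show that $M_{-1}(\kappa^{[1]})=0$. Suppose not, and apply
Lemma \ref{lem:pert}(b) to a lacunary sequence $\lambda_m\to-1$. As
$\kappa^{[1]}(U)=1$, the resulting $\kappa_m$ are classical. By
Jacquet--Langlands, they come from $p$-ordinary elliptic cusp forms of
weight $2\lambda_m+2$ and level dividing $pq$. The projectors $P_m$ can be
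taken over $\Q_p$ and have fixed rank, so all the Hecke eigenvalues lie in
one finite extension $E/\Q_p$.

Let $\mathcal G$ be the Galois group of the maximal extension of $\Q$
unramified outside $pq\infty$, let $\mathcal G_p$ be a decomposition group
at $p$, and let $\epsilon$ be the cyclotomic character. Our cusp forms have
irreducible representations $\rho_m:\mathcal G\to\GL_2(E)$, with Frobenius
traces $\ell^{\lambda_m}\kappa_m(T_\ell)$. Hence
$\tr\rho_m\to1+\epsilon^{-1}$ uniformly.

Fix $\tau$ in the inertia group at $p$ with $\epsilon(\tau)$ of infinite
order. Write
$\rho_m=\left(\begin{smallmatrix}a_m&b_m\\ c_m&d_m\end{smallmatrix}\right)$
in a basis where $\rho_m(\tau)$ is diagonal with entries $1$ and
$\epsilon(\tau)^{2\lambda_m+1}$. Comparing the traces at $g$ and $g\tau$
shows that $a_m\to1$ and $d_m\to\epsilon^{-1}$ uniformly. By ordinarity the
second basis vector spans a $\mathcal G_p$-stable line, so $b_m$ vanishes on
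$\mathcal G_p$. By irreducibility we may scale the basis so that
$\sup|b_m|=1$.

For each $k$ and all large $m$, the function $\epsilon b_m\bmod p^k$ is a
continuous cocycle of $\mathcal G$ with values in $(\cO_E/p^k)(1)$. There
are finitely many such cocycles. So a subsequence of the $\epsilon b_m$
converges to a nonzero cocycle with values in $E(1)$ which vanishes on
$\mathcal G_p$. It is not a coboundary, since it vanishes at $\tau$. But
Kummer theory gives $H^1(\mathcal G,E(1))=\Z[1/pq]^\times\otimes E$, and
this injects into $H^1(\Q_p,E(1))$ because $\log_pq\ne0$. This is a
contradiction.
\end{proof}

\begin{prop}\label{prop:one}
The constant function is a base point with profile $(h(d)/h(d_0))^2$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:eis}, $P$ has rank one. On classical forms it is the
average over $G(\Q)\bs G(\A_f)$. Take $T=1$. The $x\in V$ with $Q(x)=|d|$
are the square roots of $d$. They exist because $q$ does not split in
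$F=\Q(\sqrt d)$, and they form one $G(\Q)$-orbit. The stabilizer of one of
them, $x_d$, is the torus $Z=F^\times/\Q^\times$, and $\chi_d\circ\nu$ is
trivial on each $Z_\ell$. Give the image of $\cO_{F,\ell}^\times$ in
$Z_\ell$ volume $1$. Since $d<-4$, the mass of $Z(\Q)\bs Z(\A_f)$ is then
$h(d)$. Unfolding gives
\[ \int_{G(\Q)\bs G(\A_f)}\Theta_{d,0}(g)\,dg
  =h(d)\prod_\ell\int_{Z_\ell\bs G_\ell}(g\Phi_{d,\ell})(x_d)\,dg \]
for factorizable $\Phi$.

For $\ell\notin S$, the square roots of $d$ in $L_\ell$ form one
$K_\ell$-orbit, whose stabilizer is the image of $\cO_{F,\ell}^\times$. If
$\ell\mid d$, they reduce to nonzero isotropic vectors. In all cases
$\Phi_{d,\ell}$ is $K_\ell$-invariant and takes the values $\pm1$ on this
orbit, so the local integral is $\pm1$. For $\ell\in S$, the vector
$x_d/u_\ell$ is conjugate to $x_{d_0}$, so the local integrals for $d$ and
$d_0$ agree up to sign.

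It remains to make the integrals at $S$ nonzero. Take $\Phi_\ell$ to be the
characteristic function of a small neighborhood of a point in the orbit of
$x_{d_0}$. At $p$, we can choose this neighborhood inside some $\cU_c$, by
\eqref{eq:contract}. Averaging over $K^pJ$ does not change the integrals,
and produces a datum.
\end{proof}

\section{Lifting congruences}\label{sec:lift}

\subsection{Endoscopic base points}

\begin{thm}\label{thm:glue}
Let $(\pi',\alpha')$ and $(\pi'',\alpha'')$ be good forms, and let
$(\Sigma,\Gamma)$ be compatible with their levels. There is a sequence of
good forms of level $(\Sigma,\Gamma)$, with cuspidal parameters of full
monodromy, which converges to
\[ \big((H_\ell(\Pi')H_\ell(\Pi'')),\ R_{\Pi'}R_{\Pi''}\big). \]
\end{thm}

\begin{proof}
Choose a way to interleave an $n'$-tuple $a'$ and an $n''$-tuple $a''$,
preserving the order within each, so that the first two entries are $a'_1$
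and $a''_1$ in some order. Exchanging these two entries changes the sign of
the left side of \eqref{eq:sign}. Fix the order for which \eqref{eq:sign}
\emph{fails}, and denote this interleaving by $a'\star a''$. Put
$\tilde s=s'\star s''$, and note that $\tilde s_i<0$ for $i\ge3$.

\emph{Step 1: an eigensystem which does not occur.} By Proposition
\ref{prop:base} and Theorem \ref{thm:deform}, we may replace $\pi'$ and
$\pi''$ by arbitrarily close good forms with the same slopes. So we may
assume that $\Pi'$ and $\Pi''$ are cuspidal, and that $w^-=w'\star w''$ is
decreasing, with all gaps larger than $\sum|\tilde s_i|$. Let $\kappa^-$ be
the eigensystem on $G$ given by $\Pi'\boxplus\Pi''$, the tuple
$\alpha'\star\alpha''$ and the weight $w^-$. By Lemma \ref{lem:class},
$M_{\lambda^-}(\kappa^-)$ is classical. By (E1) and Lemma \ref{lem:sign}, it
is zero.

\emph{Step 2: exchanging the two largest weights.} Choose $w'_m\to w'$ and
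$w''_m\to w''$ such that exchanging the first two entries of
$\tilde w_m=w'_m\star w''_m$ gives a lacunary sequence $w_m$. This is
possible because convergence of weights imposes only congruence conditions.
Theorem \ref{thm:deform} gives good forms $(\pi'_m,\alpha'_m)$ and
$(\pi''_m,\alpha''_m)$ of weights $w'_m$ and $w''_m$, with cuspidal
parameters. Put $\Pi_m=\Pi'_m\boxplus\Pi''_m$ and
$\alpha_m=\alpha'_m\star\alpha''_m$.

Let $\tilde\kappa_m$ be the eigensystem given by $\Pi_m$, $\alpha_m$ and the
non-dominant weight $\tilde w_m$. The eigensystems of both factors converge,
so $\tilde\kappa_m\to\kappa^-$. Also $\tilde w_m\to w^-$. By Step 1 and
Lemma \ref{lem:pert}(a),
\begin{equation}\label{eq:nocomp}
 M_{\tilde\lambda_m}(\tilde\kappa_m)=0\quad\text{for large }m.
\end{equation}

\emph{Step 3: a good endoscopic form.} In decreasing order, the weight of
$\Pi_m$ is $w_m$, so now \eqref{eq:sign} holds. Hence there is an
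automorphic $\pi_m$ of level $(\Sigma,\Gamma)$ with parameter $\Pi_m$. For
large $m$ the $\alpha_{m,i}^{\pm1}$ have distinct valuations, so
$(\pi_m,\alpha_m)$ is a refined form. Let $\kappa_m$ be its eigensystem and
$g_j$ the gaps of $w_m$. Its slopes are
\[ \tilde s_1+g_1,\quad\tilde s_2-g_1,\quad\tilde s_3,\ \dots,\ \tilde s_n. \]
For large $m$, all but the first are negative.

For $j\ge2$ we have $\ord\kappa_m(U_j)=\tilde s_1+\dots+\tilde s_j<g_j$, so
the $j$-th companion does not occur. The first companion is exactly
$\tilde\kappa_m$ in weight $\tilde w_m$, and it does not occur by
\eqref{eq:nocomp}. Lemma \ref{lem:class} shows that
$M_{\lambda_m}(\kappa_m)$ is classical. The central values for the $d_0$ are
products of nonzero values, so $(\pi_m,\alpha_m)$ is good.

Since $H_\ell$ and $R$ are multiplicative and bounded, the $\pi_m$ converge
to the stated limit. By Proposition \ref{prop:base} and Theorem
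\ref{thm:deform}, each $\pi_m$ is itself a limit of good forms with cuspidal
parameters of full monodromy. A diagonal sequence finishes the proof.
\end{proof}

\subsection{Eisenstein congruences in all ranks}

\begin{proof}[Proof of Theorem B]
Call a level of rank $n$ \emph{Eisenstein} if some sequence of good forms of
that level converges to
\[ \big(((X-1)^n(X-\ell)^n),\ (h(d)/h(d_0))^{2n}\big). \]
By Proposition \ref{prop:one} and Theorem \ref{thm:deform}, the rank one
levels $\mathbf b_i=(\{q_i\},\emptyset)$ are Eisenstein. By Theorem
\ref{thm:glue} and a diagonal argument, a level compatible with two
Eisenstein levels is Eisenstein. The table lists a level $\mathbf l_n$ of
each rank, and two levels of smaller rank with which it is compatible. Here
$\mathbf l_1=\mathbf b_1$ and $k\ge1$.
\[
\begin{array}{c|c|c|l}
 n&\Sigma&\Gamma&\text{compatible with}\\ \hline
 2&\{q_1\}&\{q_2\}&\mathbf l_1,\ \mathbf b_2\\
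 3,\ 4&\emptyset&\{q_1,q_2\}&\mathbf l_{n-1},\ \mathbf b_2\\
 4k+1&\{q_3\}&\{q_1,q_2\}&\mathbf l_{n-1},\ \mathbf b_3\\
 4k+2&\{q_3\}&\{q_1,q_2\}&\mathbf l_{n-1},\ \mathbf b_2\\
 4k+3,\ 4k+4&\emptyset&\{q_1,q_2\}&\mathbf l_{n-4},\ \mathbf l_4
\end{array}
\]
By induction every $\mathbf l_n$ is Eisenstein. So there is a good form of
rank $n$ satisfying (i), with
$R_\Pi(d)\equiv(h(d)/h(d_0))^{2n}\bmod p^r$ for all $d\in\cD$. Applying
Theorem \ref{thm:deform} to it gives infinitely many cuspidal $\Pi$ with
full monodromy which satisfy the same congruences. Then (ii) holds with
\[ \Omega=h(d_0)^{-2n}\,|d_0|^{w_1+\dots+w_n}L(1/2,\Pi\otimes\chi_{d_0}).
   \qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem A]
Apply Theorem B with $p=3$, $r=1$ and $\{q_i\}=\{2,5,7\}$. Then
$L(1/2,\Pi\otimes\chi_d)\ne0$ for every $d\in\cD$ with $3\nmid h(d)$. The
density of $\cD$ among negative fundamental discriminants is
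\[ \prod_{q\in\{2,5,7\}}\frac{q+2}{2(q+1)}=\frac7{32}. \]
By the Davenport--Heilbronn theorem with local conditions
\cite[Corollary 4]{BV}, the $3$-torsion subgroup of the class group has
average order $2$ on $\cD$. Its order is at least $3$ when $3\mid h(d)$.
Hence the $d$ with $3\nmid h(d)$ have lower density at least $\frac12$ in
$\cD$.
\end{proof}

\end{document}
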